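\documentclass{article}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
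\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}

\title{On the smooth linearization of Lie algebroids\\ and semisimple actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We prove a smooth linearization theorem for Lie algebroids whose isotropy is semisimple, of any real rank. Its main hypothesis is an analogue of the one in Thurston's stability theorem: in the linear model, no finite-index subgroup of the stabilizer of a closed orbit maps nontrivially to $\R$. We deduce a Reeb stability theorem for compact leaves with noncompact isotropy. The same condition governs the smooth linearization problem for semisimple Lie algebra actions studied by Guillemin--Sternberg and Cairns--Ghys. It is always sufficient. It is necessary and sufficient for actions on vector bundles, and also for ordinary actions provided that no simple ideal acts with the Dynkin index of its adjoint representation.
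\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the main purposes of holonomy is to describe a neighborhood of a leaf. For regular foliations the model result is the stability theorem of Reeb~\cite{Reeb}, by which a foliation agrees with its linear approximation near a compact leaf with finite fundamental group. Thurston~\cite{Thurston} showed that, when the linear holonomy is trivial, it is enough for the fundamental group to have no nonzero homomorphism to $\R$.

Joshi and Villatoro~\cite{JV} recently constructed a holonomy groupoid for Lie algebroids, and it is natural to ask for the stability theorems that should accompany it. The question is already difficult when the leaf is a point. The linear approximation is then an action algebroid $\fg\ltimes V$, and we arrive at the linearization problem of Weinstein~\cite{Weinstein}.

Suppose that $\fg$ is semisimple. Linearization is then always possible formally~\cite{Weinstein} and analytically (Zung~\cite{Zung}). In the smooth category, Monnier and Zung~\cite{MonnierZung} proved it for compact $\fg$, extending Conn's theorem for Poisson structures~\cite{Conn}. For Poisson structures a noncompact case, $\mathfrak{sl}_2(\C)$, was later obtained by M\u{a}rcu\c{t} and Zeiser~\cite{MarcutZeiser}.

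The corresponding problem for actions is older. An action of a semisimple Lie algebra is linearizable at a fixed point formally (Hermann~\cite{Hermann}) and analytically (Guillemin--Sternberg~\cite{GS}, Kushnirenko~\cite{Kushnirenko}). Guillemin and Sternberg found a smooth counterexample for $\mathfrak{sl}_2(\R)$ on $\R^3$. Cairns and Ghys~\cite{CG} proved that smooth actions of $\mathrm{SL}_n(\R)$ on $(\R^n,0)$ are linearizable, and constructed non-linearizable actions of $\mathrm{SL}_2(\R)$ on $\R^3$ and of $\mathrm{SL}_3(\R)$ on $\R^8$. The answer therefore depends on the representation $V$. To our knowledge, no general criterion was known for either problem.

In this article we give such a criterion. The obstructions to smooth linearization are carried by the closed orbits of $V$, which accumulate at the origin, and they are removed by imposing Thurston's hypothesis on those orbits.

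\subsection*{Summary of Construction}

We prove that smooth deformations of the linear model are locally trivial. The argument is an induction over slice representations, and each inductive step has three parts.

\subsubsection*{The fixed set}
Along the fixed set, the deformation is trivialized to infinite order by finite-dimensional arguments. These follow Stowe~\cite{Stowe}, Crainic--Fernandes~\cite{CF}, Nijenhuis--Richardson~\cite{NR} and Hermann.

\subsubsection*{Minimal vectors}
Rescaling turns what remains into a new deformation near the unit sphere. The closed orbits there have smaller stabilizers, so the inductive hypothesis applies to their slices. This solves the problem on a cone around the set of minimal vectors.

\subsubsection*{Adjoint flows}
Outside that cone, the adjoint flow of the moment map is an exponential contraction, and we conclude in the manner of Sternberg~\cite{Sternberg}. A retraction of flat cochains towards the closed orbits was used for $\mathfrak{sl}_2(\C)$ in~\cite{MarcutZeiser}. The induction lets us avoid any estimate for the flow near the minimal vectors.

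\subsection*{Main Results}
Let $\fg$ be a real semisimple Lie algebra, $G$ its simply connected group, and $V$ a finite-dimensional real representation. We consider the following conditions.
\begin{itemize}
\item[(T)] For every $v\in V$ with closed orbit, no open subgroup of finite index in $G_v$ has a nonzero continuous homomorphism to $\R$.
\item[(Z)] The isotropy algebra $\fg_v$ has trivial center for a dense set of $v\in V$.
\item[(P)] For every $v\in V$ with closed orbit, the rank of $\pi_2(Gv)$ is the dimension of the center of $\fg_v$.
\end{itemize}
We call (T) the \emph{Thurston condition}. Condition (Z) says that $\fg\ltimes V$ has no nonzero strongly central elements in the sense of~\cite{JV}, so that it equals its own holonomy algebroid. Our results are as follows.
\begin{enumerate}
\item Assume (T), and either (Z) or (P). Then every smooth Lie algebroid with linear part $\fg\ltimes V$ at a fixed point is smoothly linearizable (Theorem~\ref{thm:algebroid}).
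\item Assume (T) and (Z). Then a Lie algebroid is linearizable around every compact leaf with finite fundamental group, isotropy $\fg$ and normal representation $V$ (Theorem~\ref{thm:leaf}).
\item If the stabilizer of some closed orbit has a nonzero continuous homomorphism to $\R$, there is a non-linearizable Lie algebroid with linear part $\fg\ltimes V$ (Theorem~\ref{thm:character}).
\item Condition (T) implies that every smooth $\fg$-action with linear part $V$ is smoothly linearizable. The converse holds unless the trace form of $V$ equals the Killing form on some simple ideal. For actions on vector bundles the converse holds without exception (Theorem~\ref{thm:actions}).
\end{enumerate}
For example, the algebroids and actions with linear part $\mathfrak{so}(p,q)\ltimes\R^{p+q}$, $p+q\geq3$, are all linearizable if and only if neither $p$ nor $q$ equals $2$. Section~\ref{sec:examples} contains further examples. The borderline cases which we do not decide are described in Remark~\ref{rem:open}.

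\section{Preliminaries and Notation}

\subsection{Lie algebroids and actions}
All objects are of class $C^\infty$.

\begin{notation}
An action of $\fg$ on $M$ is a linear map $\xi\mapsto X_\xi\in\mathfrak X(M)$ with $[X_\xi,X_\eta]=-X_{[\xi,\eta]}$. A representation acts by $X_\xi(x)=\xi x$. The action algebroid is $M\times\fg$ with anchor $\rho(\xi)=-X_\xi$. We identify elements of $\fg$ with constant sections.
\end{notation}

If the anchor of a Lie algebroid $A\to M$ vanishes at $x$, then $\fg=A_x$ acts linearly on $V=T_xM$, and $\fg\ltimes V$ is the \emph{linear part} of $A$. An algebroid or an action is \emph{linearizable} if its germ at $x$ is isomorphic to the germ of its linear part at $0$. The linear part of an action by infinitesimal automorphisms of a vector bundle is the diagonal action on $V\times W\to V$, where $W$ is the fiber over $x$.

A submanifold $S$ is a \emph{transversal} if it is transverse to the anchor. In this case $A_S=\rho^{-1}(TS)$ is a Lie algebroid over $S$. We use two known normal form theorems.

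\begin{theorem}[{\cite[Theorem 1.2]{MonnierZung}}]\label{thm:levi}
Let $A$ have linear part $\fg\ltimes V$ at a fixed point, and let $\fk\subset\fg$ be a compact semisimple subalgebra. There is a local identification of $A$ with $V\times\fg$ in which the anchors $\rho(\xi)$ and the brackets $[\xi,\eta]$, for $\xi\in\fk$ and $\eta\in\fg$, are those of $\fg\ltimes V$.
\end{theorem}

\begin{theorem}[{\cite{BLM}}]\label{thm:split}
Let $S$ be a transversal of $A$. Near $S$ there is a section $\epsilon$ which vanishes on $S$ and whose anchor is Euler-like, that is, has the Euler field of the normal bundle as its linear part. Any such $\epsilon$ canonically determines a germ of tubular neighborhood $p\colon U\to S$ and an isomorphism
\[ A|_U\cong p^!A_S=TU\times_{TS}A_S. \]
Its components are the anchor and the limit of the adjoint flow of $\epsilon$ as $t\to-\infty$.
\end{theorem}

\subsection{Closed orbits}
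Let $\bar G=G/\Delta$ be the image of $G$ in $\GL(V\oplus\fg)$. The subgroup $\Delta$ is discrete and central. Choose inner products on $V$ and $\fg$ for which $\bar G$ is stable under transposition. The Cartan decomposition reads
\[ G=\hat K\exp(\fp),\qquad \hat K=K_G\times\R^c. \]
Here $\fp$ acts by symmetric operators, $\hat K$ acts orthogonally, $\hat K/\Delta$ is compact, and $K_G$ is compact, semisimple and simply connected.

Call a subgroup $H\supset\Delta$ \emph{self-adjoint} if $H/\Delta$ is stable under transposition and is open in a real algebraic group. Then $H/\Delta$ has finitely many components, $H=(H\cap\hat K)\exp(\fh\cap\fp)$, and $\fh$ acts semisimply on every finite-dimensional $\fg$-module.

\begin{notation}
Let $H$ be self-adjoint and let $N\subset V$ be an $H$-invariant subspace. The \emph{moment map} $\mu\colon N\to\fh\cap\fp$ is defined by $\langle\mu(x),\xi\rangle=\langle\xi x,x\rangle$. The elements of $\calM=\mu^{-1}(0)$ are the \emph{minimal vectors}.
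\end{notation}

We need the following facts from real invariant theory \cite{Birkes,Luna73,Luna75,RS}.
\begin{itemize}
\item[(G1)] An $H$-orbit in $N$ is closed if and only if it meets $\calM$. It then meets $\calM$ in a single orbit of $H\cap\hat K$. Stabilizers of minimal vectors are self-adjoint.
\item[(G2)] Every orbit closure contains exactly one closed orbit, and the resulting map $\varpi\colon N\to\calM/(H\cap\hat K)$ is continuous. There is an invariant polynomial map $q\colon N\to\R^n$ each of whose fibers contains finitely many closed orbits.
\item[(G3)] Let $w\in\calM$ and $N'=N\cap(\fh w)^\perp$. There is an $H_w$-invariant open neighborhood $S$ of $0$ in $N'$ such that $[h,y]\mapsto h(w+y)$ is an open embedding $H\times_{H_w}S\to N$.
\end{itemize}
The image in (G3) is called a \emph{tube}. An invariant open set contains every point whose orbit closure meets it. Hence a tube contains the closed invariant neighborhood $\varpi^{-1}(B)$ of $w$, for every small compact neighborhood $B$ of $\varpi(w)$.

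\section{Deformations of a linear algebroid}

\subsection{Slice pairs}
A \emph{character} of a Lie group will mean a continuous homomorphism to $\R$. By Lemma~\ref{lem:characters}, condition (T) is equivalent to the following: the stabilizer $H$ of every closed orbit has finitely many components, and its identity component $H^0$ has no nonzero character.

\begin{definition}
\emph{Slice pairs} are defined recursively. The pair $(G,V)$ is one. If $(H,N)$ is a slice pair and $w\in N$ is minimal, then $(H_w,N\cap(\fh w)^\perp)$ is a slice pair. We write $K_H=H\cap K_G$.
\end{definition}

The next lemma is proved in Appendix~\ref{app:stabilizers}.

\begin{lemma}\label{lem:pairs}
Assume (T). Let $(H,N)$ be a slice pair and $K=K_H$.
\begin{enumerate}
\item We have $\fh=\fk+[\fh,\fh]$.
\item Every closed $H$-orbit in $N$ meets $\calM$ in a single $K$-orbit.
\item If (Z) holds, then $\fh_x$ has trivial center for a dense set of $x\in N$.
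\item If (P) holds, then $\fk/[\fk,\fk]\to\fh/[\fh,\fh]$ is an isomorphism.
\end{enumerate}
\end{lemma}

\subsection{The deformation complex}
To treat algebroids and actions at the same time, we fix a Lie group $Q$ and a homomorphism $\varphi\colon G\to Q$. For the theorems on Lie algebroids, $Q$ will be trivial.

\begin{definition}
A \emph{$Q$-algebroid} is a Lie algebroid $A\to M$ with a Lie algebroid morphism $\Theta\colon A\to\fq$. It acts on the principal bundle $M\times Q$ through the vector fields $(\rho(\alpha),-\Theta(\alpha)^R)$, where $R$ denotes right-invariant extension. An \emph{isomorphism} of $Q$-algebroids consists of an isomorphism of algebroids and an isomorphism of principal bundles which cover the same map and intertwine these actions.
\end{definition}

Let $(H,N)$ be a slice pair and $K=K_H$. Put $\Omega=C^\infty(N)\otimes\Lambda\fh^*$, and consider the graded Lie algebra $\fL=\mathrm{Der}(\Omega)\ltimes(\Omega\otimes\fq)$. We use the same notation over open subsets of $N$, and for elements depending on parameters. As a vector space,
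\[ \fL^p=C^\infty\big(N,\ (\Lambda^{p+1}\fh^*\otimes\fh)\oplus(\Lambda^p\fh^*\otimes(N\oplus\fq))\big). \]
For trivial $Q$ this is the deformation complex of Crainic and Moerdijk~\cite{CM}, up to a shift. The low degrees have the usual meaning.
\begin{itemize}
\item $Q$-algebroid structures on $N\times\fh$ are the elements $m=(d_m,\Theta)\in\fL^1$ with $[m,m]=0$. For a function $f$ we have $[m,fu]=(d_mf)u+f[m,u]$.
\item A time-dependent $u\in\fL^0$ generates automorphisms $F_t$ of the bundles $N\times\fh$ and $N\times Q$, and $\frac{d}{dt}F_t^*b=F_t^*[u,b]$.
\item An element $\zeta\in\fL^{-1}$ is a section. The element $[m,\zeta]$ generates its adjoint flow, which preserves $m$ and covers the flow of $\rho(\zeta)$.
\end{itemize}
Let $m_0$ be the action algebroid $\fh\ltimes N$, with $\Theta=d\varphi|_\fh$. Up to signs, $d=[m_0,\cdot\,]$ is the total Chevalley--Eilenberg differential of $\fh$ with coefficients in the two-term complex
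\begin{equation}\label{eq:twoterm}
C^\infty(N)\otimes\fh\longrightarrow C^\infty(N)\otimes(N\oplus\fq),\qquad \sigma\longmapsto\big(-\sigma(x)x,\ d\varphi(\sigma(x))\big).
\end{equation}

The group $K$ acts on $N$, on $\fh$, and on $Q$ by left multiplication through $\varphi$. Let $\fL_K\subset\fL$ consist of the $K$-invariant elements which commute with the constant sections $\fk\subset\fL^{-1}$. This subalgebra is the relative complex of $(\fh,K)$ with coefficients in \eqref{eq:twoterm}.

\begin{definition}
A structure $m$ is \emph{adapted} if $m-m_0\in\fL^1_K$. An isomorphism is \emph{adapted} if it is $K$-equivariant and fixes the constant sections in $\fk$.
\end{definition}

Thus $m$ is adapted when it is $K$-invariant and the adjoint flows of the sections in $\fk$ are the linear ones. In this case $[m,\cdot\,]$ preserves $\fL_K$. Flows of elements of $\fL_K^0$ are adapted.

\subsection{Polynomial cohomology}
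Write $N=N_0\oplus N_1$, where $N_0=N^\fh$ and $N_1$ is its orthogonal complement. We denote points by $x=(z,y)$ and put $\delta_\tau(z,y)=(z,\tau y)$. An element $b\in\fL$ has \emph{weight} $k$ if $\delta_\tau^*b=\tau^kb$. Weights are at least $-1$, and $m_0$ has weight $0$.

Let $E_k^\bullet$ be the finite-dimensional complex of elements of weight $k$ which are independent of $z$, are $K^0$-invariant, and commute with $\fk\subset\fL^{-1}$. The weight $k$ part of $\fL_K$ consists of the $K$-equivariant maps $N_0\to E_k$, and $d$ acts on these pointwise. We give each $E_k$ a $K$-invariant inner product.

\begin{proposition}\label{prop:vanishing}
Assume (T). Assume also that (Z) holds, or (P) holds, or $d\varphi$ is injective. Then $H^1(\fh,\fk;N)=0$, and $H^1(E_k)=0$ for all $k$.
\end{proposition}
\begin{proof}
For a finite-dimensional semisimple $\fh$-module $W$, Wigner's lemma \cite[I.4.1]{BW} gives
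\[ H^p(\fh,\fk;W)=H^p(\fh,\fk)\otimes W^\fh. \]
By Lemma~\ref{lem:pairs}(1), $H^1(\fh,\fk)=0$. This proves the first claim.

Restrict \eqref{eq:twoterm} to polynomials on $N_1$, and let $\mathcal K$ and $\mathcal C$ be the kernel and cokernel. By semisimplicity the two-term complex splits, so
\[ \bigoplus_kH^1(E_k)=H^2(\fh,\fk;\mathcal K)\oplus H^1(\fh,\fk;\mathcal C)=H^2(\fh,\fk)\otimes\mathcal K^\fh. \]
If $d\varphi$ is injective, then $\mathcal K=0$. An element $\sigma\in\mathcal K^\fh$ is an equivariant map with $\sigma(y)\in\fh_y$, so $\sigma(y)$ is central in $\fh_y$. Hence (Z) gives $\mathcal K^\fh=0$.

Finally assume (P), and let $c$ be a relative $2$-cocycle with real coefficients. Both $\fh$ and $\fk$ are reductive, so Lemma~\ref{lem:pairs}(4) shows that $H^p(\fh)\to H^p(\fk)$ is an isomorphism for $p=1,2$. Since $c$ vanishes on $\fk$, we have $c=db$ with $b\in\fh^*$. The cocycle $b|_\fk$ extends to a cocycle of $\fh$, which we may subtract from $b$. Then $b$ is a relative cochain. Thus $H^2(\fh,\fk)=0$.
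\end{proof}

\section{Examples of the Thurston Condition}\label{sec:examples}

Recall that a closed orbit $\calO=G/H$ has $\pi_1(\calO)=\pi_0(H)$ and $\pi_2(\calO)=\pi_1(H)$. Also, the ray through a nonzero minimal vector meets infinitely many closed orbits. By (G2), some invariant polynomial is nonconstant on this ray.

\begin{enumerate}
\item (Compact Lie algebras) If $\fg$ is compact, all stabilizers are compact. Both (T) and (P) hold for every $V$.

\item (No invariants) If all invariant polynomials are constant, the origin is the only closed orbit, so (T) and (P) hold. This applies to $\mathfrak{sl}_n(\R)$ on fewer than $n$ copies of $\R^n$, to $\mathfrak{sp}_{2n}(\R)$ on $\R^{2n}$, and to $\mathfrak{sl}_{2n+1}(\R)$ on $\Lambda^2\R^{2n+1}$. The case of one copy of $\R^n$ is the one treated in~\cite{CG}.

\item (Quadrics) Let $\mathfrak{so}(p,q)$ act on $\R^{p+q}$, with $p,q\geq1$ and $p+q\geq3$. The nonzero closed orbits are components of quadrics homotopy equivalent to $S^{p-1}$ or $S^{q-1}$. If $p$ or $q$ equals $2$, some stabilizer maps onto $\mathbb Z$. Otherwise these orbits are simply connected and have semisimple isotropy, so (T) and (Z) hold.

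\item (One invariant) Consider $\mathfrak{sl}_n(\R)$ on quadratic forms for $n\geq3$, or on $\Lambda^3\R^n$ for $n=6,7,8$, or the split forms of $\mathfrak e_6$ and $\mathfrak e_7$ on $\R^{27}$ and $\R^{56}$. The invariants are generated by one polynomial, and the isotropy algebras are semisimple off its zero set~\cite{SK}. Since $\Delta$ is finite, (T) and (Z) hold.

\item (Binary forms) Let $\mathfrak{sl}_2(\C)$ act on complex binary forms of degree $n\geq1$. The stabilizer of a nonzero closed orbit is finite or has identity component $\C^*$. The second case occurs exactly when $n$ is even. Thus (T) and (P) hold for odd $n$, and (T) fails for even $n$.

\item ($\mathfrak{sl}_2(\R)$) The stabilizer of a closed orbit other than a point has infinitely many components or is isomorphic to $\R$. In both cases it has a nonzero character. Such an orbit exists unless $V$ is trivial or is the sum of $\R^2$ and a trivial representation. In these two cases (T) and (P) hold.

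\item\label{ex:adjoint} (Adjoint representations) Let $V=\fg$ be noncompact. Choose a regular element of a Cartan subalgebra with nonzero split part $\fa$. Its stabilizer has the nonzero character $\log|\det\Ad|$, computed on the sum of the positive weight spaces of $\fa$.
\end{enumerate}

\section{Rigidity of the Linear Model}\label{sec:rigidity}

\begin{theorem}\label{thm:rigidity}
Assume the hypotheses of Proposition~\ref{prop:vanishing}, and let $(H,N)$ be a slice pair. Let $m(\lambda)$ be a smooth family of adapted structures near $0\in N$, with finitely many parameters and $m(0)=m_0$. Near $(x,\lambda)=(0,0)$ there is a smooth family of adapted isomorphisms $F(\lambda)$ with
\[ F(0)=\Id,\qquad F(\lambda)^*m(\lambda)=m_0. \]
If all the anchors vanish at the origin, then $F(\lambda)$ can be chosen to fix the origin.
\end{theorem}

\subsection{Strategy of the proof}
We argue by induction on $\dim H$, and assume the theorem for all slice pairs with smaller $\dim H$. Throughout, \emph{flat} means vanishing to infinite order along $N_0$. We first make $m(\lambda)-m_0$ flat. When $N_1=0$, and in particular when $\dim H=0$, this already proves the theorem. We then find, for each partial derivative $\partial=\partial/\partial\lambda_i$, a flat solution $u\in\fL_K^0$ of
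\begin{equation}\label{eq:moser}
[m,u]=\partial m.
\end{equation}
The theorem follows by Moser's argument.

We will use polar coordinates $y=r\omega$, with $r\geq0$ and $\omega$ in the unit sphere $\mathbb S\subset N_1$. A function which is smooth in $(z,r,\omega)$ and vanishes to infinite order at $r=0$ is the same thing as a smooth flat function of $(z,y)$. The set $\calM$ is the product of $N_0$ with the cone over the compact set $\calM_1=\calM\cap\mathbb S$.

\subsection{Normalization along the fixed set}

\begin{proposition}\label{prop:formal}
After applying a smooth family of adapted isomorphisms equal to the identity at $\lambda=0$, we may assume that $m(\lambda)-m_0$ is flat. If all the anchors vanish at the origin, these isomorphisms fix the origin.
\end{proposition}
\begin{proof}
\emph{The fixed points.} At a point $x\in N^\fk=N_0\oplus N_1^\fk$, the anchor $\rho_x$ of $m(\lambda)$ is an element of $C^1(\fh,\fk;N)$. For $\lambda=0$ and $x=(z,y)$ it equals $-dy$, where $d$ now denotes the differential of this complex. The map $d\colon N_1^\fk\to\im d$ is an isomorphism. By the implicit function theorem there is a unique small $y(z,\lambda)\in N_1^\fk$ such that $\rho_{(z,y(z,\lambda))}$ is orthogonal to $\im d$. It is smooth, $K$-equivariant, and zero at $\lambda=0$.

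The identity $\rho([\xi,\eta])=[\rho(\xi),\rho(\eta)]$, evaluated at $x$, has the form $d_{x,\lambda}\rho_x=0$. Here $d_{x,\lambda}$ is a linear operator built from the structure functions and the first derivatives of the anchor, and $d_{0,0}=d$. Since $H^1(\fh,\fk;N)=0$, the operator $d$ is injective on $(\im d)^\perp$, and so is $d_{x,\lambda}$ for small $(x,\lambda)$. Therefore the anchor vanishes at $(z,y(z,\lambda))$. After translating by $y(z,\lambda)$, it vanishes along $N_0$. If the origin was fixed, then $y(0,\lambda)=0$ by uniqueness. All later transformations fix $N_0$ pointwise.

\emph{Weight zero.} There is now no term of weight $-1$. The weight zero term is $m_0+e(z,\lambda)$, where $e$ takes values in the subspace $E'\subset E_0$ of elements with no $N_0$-component. This is a subalgebra and a direct summand of the complex $E_0$, so $H^1(E')=0$. As $e$ involves no differentiation in $z$, the equation $de+\frac12[e,e]=0$ holds pointwise.

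By the implicit function theorem there is a unique small $u(z,\lambda)\in E'^{\,0}$, orthogonal to $\ker d$, such that
\[ e'=\exp(\ad u)(m_0+e)-m_0 \]
is orthogonal to $\im d$. Then $|e'|\leq C|de'|\leq C'|e'|^2$, so $e'=0$ for small $(z,\lambda)$. The map $u$ is equivariant by uniqueness. Its time-one flow is adapted, preserves weights, and makes the weight zero term equal to $m_0$.

\emph{Positive weights.} Suppose we have found $u_1,\dots,u_{k-1}\in\fL_K^0$, of weights $1,\dots,k-1$, such that the Taylor series of
\[ \exp(\ad(u_1+\dots+u_{k-1}))m-m_0 \]
along $N_0$ starts in weight $k$. Its leading term $e_k$ satisfies $de_k=0$. By Proposition~\ref{prop:vanishing} we have $e_k=du_k$, where $u_k$ is obtained from $e_k$ by a fixed equivariant linear map. Adding $u_k$ to the sum removes $e_k$. All the $u_k$ are defined on one neighborhood of $(z,\lambda)=(0,0)$ and vanish at $\lambda=0$. Sum them by Borel's lemma, using cutoff functions of $|y|$. The time-one flow of the sum is the required isomorphism.
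\end{proof}

From now on $m(\lambda)-m_0$ is flat.

\subsection{Solution near the minimal vectors}

\begin{proposition}\label{prop:cone}
Near $(x,\lambda)=(0,0)$ there is a flat $u\in\fL_K^0$ which satisfies \eqref{eq:moser} whenever $\omega$ lies in a fixed neighborhood of $\calM_1$ in $\mathbb S$.
\end{proposition}
\begin{proof}
We may assume that $\calM_1$ is nonempty. Put $m(\tau,\lambda)=\delta_\tau^*m(\lambda)$ for $\tau>0$, and $m(\tau,\lambda)=m_0$ for $\tau\leq0$. By flatness this is a smooth family of adapted structures, defined for $|y|<3$ and small $(z,\tau,\lambda)$.

\emph{Local solutions.} Let $w\in\calM_1$. Then $\dim H_w<\dim H$. By the inductive hypothesis and Lemma~\ref{lem:induction}, there are adapted isomorphisms $F=F(\tau,\lambda)$ on a $K$-invariant neighborhood $U$ of $Kw$ such that $F(0,0)=\Id$ and $F^*m(\tau,\lambda)=m_0$. Differentiating in $\lambda_i$ gives $u'(\tau,\lambda)\in\fL_K^0$ on $U$ with
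\[ du'=F^*\partial m(\tau,\lambda). \]
The right hand side vanishes for $\tau\leq0$. Seeley's extension operator~\cite{Seeley} extends $u'|_{\tau\leq0}$ smoothly to $\tau>0$ by linear combinations of its values at negative times. The extension therefore lies in $\ker d\cap\fL_K^0$. Subtract it from $u'$ and push forward by $F$. We obtain a smooth family $u_w$ with
\begin{equation}\label{eq:local}
[m(\tau,\lambda),u_w]=\partial m(\tau,\lambda),\qquad u_w=0\ \text{ for }\tau\leq0.
\end{equation}

\emph{Cutoff functions.} By (G2) and Lemma~\ref{lem:pairs}(2), the set $q^{-1}(q(w))\cap\calM$ is a finite union of $K$-orbits. Choose a $K$-invariant function $\psi\geq0$ which equals $1$ near $Kw$, has compact support in $U\cap\{\frac12<|y|<2\}$, and whose support misses the other orbits. Then $q(w)$ does not belong to the compact set $q(\calM\cap\operatorname{supp}d\psi)$. Choose a bump function $b\geq0$ with $b(q(w))=1$ whose support misses that set.

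The derivatives of $\psi\cdot(b\circ q)$ along the linear action are supported in a compact set disjoint from $\calM$. Let $\chi_w$ be the pushforward of this function by $F$. For small $(\tau,\lambda)$, the function $\chi_w$ is supported in $\frac12<|y|<2$, and $d_{m(\tau,\lambda)}\chi_w$ is supported in a fixed compact set disjoint from $\calM$.

\emph{Gluing.} Choose finitely many $w$ such that $\sum\chi_w>0$ on $\calM_1$ at $(\tau,\lambda)=(0,0)$. For small $(z,y,\lambda)$ with $y\neq0$, define
\[ \bar\chi=\sum_w\int_{\tau>0}(\delta_\tau)_*\chi_w\,\frac{d\tau}{\tau},\qquad \bar u=\sum_w\int_{\tau>0}(\delta_\tau)_*(\chi_wu_w)\,\frac{d\tau}{\tau}. \]
Only $r/2<\tau<2r$ contributes. Substituting $\tau=rs$ gives
\[ \bar\chi=\sum_w\int_{1/2}^2\chi_w(rs,\lambda)(z,\omega/s)\,\frac{ds}{s}, \]
so $\bar\chi$ is smooth in polar coordinates up to $r=0$. The same holds for $\bar u$, and $\bar u$ is flat by the second part of \eqref{eq:local}.

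If $\omega$ lies in a small neighborhood of $\calM_1$ and $(z,r,\lambda)$ is small, then
\[ \bar\chi>0,\qquad d_m\bar\chi=0,\qquad [m,\bar u]=\bar\chi\,\partial m. \]
Thus $\bar u/\bar\chi$ solves \eqref{eq:moser} there. Multiply it by a $K$-invariant function of $\omega$ which is supported in that neighborhood and equals $1$ near $\calM_1$.
\end{proof}

\subsection{Contraction by an adjoint flow}

\begin{proposition}\label{prop:contract}
Let $c(\lambda)\in\fL^1_K$ be flat, with $[m,c]=0$. Suppose that $c$ vanishes whenever $\omega$ lies in a fixed neighborhood of $\calM_1$. Then $c=[m,u]$ near $(x,\lambda)=(0,0)$, for some flat $u\in\fL_K^0$.
\end{proposition}
\begin{proof}
The function $\nu(\omega)=|\mu(\omega)|^2$ on $\mathbb S$ has zero set $\calM_1$. Choose a regular value $\varepsilon>0$ of $\nu$ such that $c$ vanishes for $\nu<2\varepsilon$. Let $\psi\geq0$ be a function of $\nu$ which is $0$ for $\nu\leq\varepsilon/3$ and $1$ for $\nu\geq\varepsilon$. Consider the $K$-invariant section
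\[ \zeta=\psi\,\mu(\omega). \]
The anchor of $m$ vanishes along $N_0$. Hence $m$ is smooth in polar coordinates up to $r=0$, and so are $\zeta$ and $[m,\zeta]$.

The gradient of $\nu$ on $\mathbb S$ is $4(\mu(\omega)\omega-\nu\omega)$. Since $m-m_0$ is flat, the flow of $\rho(\zeta)$ satisfies
\[ \dot r=\psi\,r\big(-\nu+O(r)\big),\qquad \dot\omega=\psi\big(-\tfrac14\nabla\nu+O(r)\big),\qquad \dot z=\psi\,O(r^2). \]
For small $r$ we get $\dot r\leq-\psi\varepsilon r/4$ and $|\dot z|\leq\psi\varepsilon r/4$, and also $\dot\nu<0$ on $\{\nu=\varepsilon\}$. Therefore a small compact region $\{|z|+r\leq r_0\}$ is forward invariant, and so is its subset $\{\nu\leq\varepsilon\}$. A trajectory which lies in the support of $c$ at time $t$ has thus had $\nu>\varepsilon$ at all earlier times. It follows that such a trajectory satisfies
\begin{equation}\label{eq:decay}
r(t)\leq e^{-\varepsilon t/4}r(0).
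\end{equation}

Let $\Phi_t$ be the flow of $[m,\zeta]$, and let $b$ be either $c$ or $[\zeta,c]$. Then $b$ is flat and is supported in the support of $c$. The components of $\Phi_t^*b$ are linear combinations of the components of $b$ at the image point. By Gronwall's inequality on the compact invariant region, each derivative in $(z,r,\omega,\lambda)$ of the coefficients, and of the base flow, grows at most exponentially in $t$. Together with \eqref{eq:decay} and flatness, this gives
\[ |D^\gamma\Phi_t^*b|\leq C_{\gamma,n}\,e^{C_\gamma t}\big(e^{-\varepsilon t/4}r\big)^n \]
for every multi-index $\gamma$ and every $n$, where $C_\gamma$ does not depend on $n$. Hence $\Phi_t^*c\to0$, and
\[ u=-\int_0^\infty\Phi_t^*[\zeta,c]\,dt \]
is a smooth flat element of $\fL_K^0$. Since $[m,c]=0$ and $\Phi_t^*m=m$, we have
\[ \frac{d}{dt}\Phi_t^*c=\Phi_t^*[[m,\zeta],c]=[m,\Phi_t^*[\zeta,c]]. \]
Integrating over $t\geq0$ gives $c=[m,u]$.
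\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
By Proposition~\ref{prop:formal} we may assume that $m-m_0$ is flat. Take $u$ from Proposition~\ref{prop:cone}. Differentiating $[m,m]=0$ shows that $c=\partial m-[m,u]$ is a cocycle, so Proposition~\ref{prop:contract} applies to it. We obtain flat elements $u_i\in\fL_K^0$ with $[m,u_i]=\partial m/\partial\lambda_i$.

Let $F_s$, $0\leq s\leq1$, be the flow of $\sum_i\lambda_iu_i(s\lambda)$. It is defined near the origin for small $\lambda$, it fixes $N_0$, and $\frac{d}{ds}F_s^*m(s\lambda)=0$. Then $F(\lambda)=F_1$ has the required properties.
\end{proof}

\section{Linearization and Stability}

\subsection{Fixed points}

\begin{theorem}\label{thm:algebroid}
Let $\fg$ be semisimple. Suppose that $V$ satisfies (T), and either (Z) or (P). Then every Lie algebroid with linear part $\fg\ltimes V$ at a fixed point is linearizable, by an isomorphism whose linear part is the identity.
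\end{theorem}
\begin{proof}
Let $Q$ be trivial. Theorem~\ref{thm:levi}, applied to the Lie algebra of $K_G$, presents the algebroid as an adapted structure $m$ for the slice pair $(G,V)$. Let $m(\tau)$ be the pullback of $m$ by $x\mapsto\tau x$. This extends to a smooth adapted family with $m(0)=m_0$. By Theorem~\ref{thm:rigidity}, the germ of $m(\tau)$ at the origin is isomorphic to that of $m_0$ for small $\tau>0$. The same therefore holds for $m$. The linear part of the isomorphism is an automorphism of $\fg\ltimes V$, and we compose with its inverse.
\end{proof}

\begin{proposition}\label{prop:actions}
Suppose that $V$ satisfies (T). Let $\fg$ act on a vector bundle over $M$, with linear part $V$ at a fixed point of $M$. Then the action is linearizable by a vector bundle isomorphism. In particular, every action with linear part $V$ is linearizable.
\end{proposition}
\begin{proof}
Let $W$ be the fiber over the fixed point. Since $K_G$ is compact and simply connected, the action of its Lie algebra integrates over an invariant neighborhood of the fixed point. By Bochner's theorem and averaging, we may assume that $M\subset V$ is open and that $K_G$ acts linearly on the bundle $M\times W$.

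Take $Q=G\times\GL(W)$ and the diagonal homomorphism $\varphi$, so that $d\varphi$ is injective. Let $X$ be the induced action on the frame bundle $P=M\times\GL(W)$. The vector fields $(X_\xi,\xi^R)$ on $P\times G=M\times Q$ make the action algebroid an adapted $Q$-algebroid. The rescaling argument of the previous proof shows that it is isomorphic to $m_0$.

In particular, over a neighborhood of the origin, there is a $Q$-equivariant diffeomorphism taking the foliation spanned by the fields $(X_\xi,\xi^R)$ to the corresponding foliation for the linear action. The leaves of the latter are locally the fibers of $(p,g)\mapsto g^{-1}p$. Composing, we find a submersion
\[ P\times G\to V\times\GL(W),\qquad (p,g)\mapsto g^{-1}\psi(p), \]
whose fibers are spanned by the fields $(X_\xi,\xi^R)$. These are complementary to $P\times\{1\}$, so $\psi$ is a local diffeomorphism. It commutes with $\GL(W)$, covers a map fixing the origin, and satisfies $d\psi(X_\xi)=\xi\psi$. Thus $\psi$ linearizes the action.
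\end{proof}

\subsection{Compact leaves}
The linear model of $A$ around an embedded leaf $L$ is the action algebroid $A|_L\ltimes\nu_L$ of the canonical representation on the normal bundle.

\begin{theorem}\label{thm:leaf}
Let $L$ be a compact leaf of a Lie algebroid $A$, with finite fundamental group, semisimple isotropy algebra $\fg$, and normal representation $V$ satisfying (T). Suppose that (Z) holds, or that (P) holds and $\pi_2(L)$ is finite. Then $A$ is isomorphic to $A|_L\ltimes\nu_L$ in a neighborhood of $L$.
\end{theorem}
\begin{proof}
Choose a tubular neighborhood and identify the vector bundle $A$ with the pullback of $A|_L$. Rescaling the fibers of $\nu_L$ by $\tau$ gives a smooth family $A_\tau$, where $A_0$ is the linear model. Regard the family as one algebroid $\calA$ over a neighborhood of $L\times\{0\}$ in $\nu_L\times\R$. Call a derivation of the algebroid $\calA$ a \emph{lift} if its symbol is tangent to $L\times\R$ and projects to $\partial_\tau$. It suffices to find a lift near $L\times\{0\}$, since its flow identifies $A_0$ with $A_\tau$ near $L$ for small $\tau>0$.

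Lifts exist near each $x\in L$. Indeed, Theorem~\ref{thm:split} gives a local isomorphism $\calA\cong TU\times\mathcal B$, where $U$ is a ball in $L$ and $\mathcal B$ is the rescaling family of the slice algebroid at $x$. Theorem~\ref{thm:algebroid} linearizes the slice algebroid. Conjugating the linearization by the rescalings trivializes $\mathcal B$, smoothly across $\tau=0$.

The germs of lifts form a torsor under the sheaf $\mathcal D$ on $L$ of germs of derivations whose symbol is tangent to $L\times\R$ and annihilates $\tau$. Define $\mathcal Z$ and $\mathcal E$ by the exact sequence of sheaves on $L$
\[ 0\to\mathcal Z\to\Gamma(\calA)\xrightarrow{\ \ad\ }\mathcal D\to\mathcal E\to0. \]
We claim that $\mathcal Z$ and $\mathcal E$ are locally constant. Let $\partial_i$ be the coordinate sections of $TU$. A section of $\mathcal Z$ commutes with them, so it is invariant under translations of $U$. For $D\in\mathcal D$, the identity $D[\partial_i,\partial_j]=0$ and the Poincar\'e lemma give a section $\alpha$ with $D\partial_i=[\partial_i,\alpha]$. Then $D+\ad_\alpha$ annihilates every $\partial_i$, and so it is translation invariant. An inner derivation $\ad_\alpha$ annihilates every $\partial_i$ exactly when $\alpha$ is translation invariant. Hence $\mathcal E|_U$ is the cokernel of a map of constant sheaves. This proves the claim.

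For a local system of real vector spaces, the cohomology of $L$ injects into that of its finite universal cover. Therefore $H^1(L;\mathcal E)=0$, and $H^2(L;\mathcal Z)=0$ if $\pi_2(L)$ is finite. Under (Z) we have $\mathcal Z=0$, because its sections take values in the centers of the isotropy algebras. Since $\Gamma(\calA)$ is fine, in both cases $H^1(L;\mathcal D)=0$. The torsor thus has a global section, which is the required lift.
\end{proof}

\section{Non-linearizable Algebroids and Actions}

\subsection{Twisting along a closed orbit}
Fix a nonzero minimal vector $v\in V$, with stabilizer $H$, slice $N=(\fg v)^\perp$ and tube $G\times_HS$. Note that $v\in N$. The group $H$ acts on $G\times S$ by $h(g,y)=(gh^{-1},hy)$.

We first construct an invariant cutoff function. Choose a compact neighborhood $B$ of $\varpi(v)$ which consists of classes of norm strictly between $|v|/2$ and $2|v|$. Take it so small that $\varpi^{-1}(B)$ lies in the tube and $q$ takes the value $q(v)$ only once on $B$. Let $b$ be a bump function which equals $1$ near $q(v)$ and whose support misses $q(\partial B)$. The function $f$ which equals $b\circ q$ on $\varpi^{-1}(B)$ and $0$ elsewhere is smooth and $G$-invariant, and it equals $1$ near $v$.

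\begin{lemma}\label{lem:twist}
Let $\fe$ be a finite-dimensional representation of $H$. Let $\vartheta$ be a closed, $H$-equivariant, $\fe$-valued $1$-form on $G$, and put $\beta_\xi=\vartheta(\xi^R)$. Let $Y\colon\fe\to\mathfrak X(G\times S)$ be an $H$-equivariant linear map. Suppose that its values are left $G$-invariant, commute with each other, annihilate all $\beta_\xi$, and are supported over $\varpi^{-1}(B)$. Then, for every $\varepsilon$, the vector fields
\[ X^\varepsilon_\xi=\xi^R+\varepsilon\,Y(\beta_\xi) \]
descend to the tube and extend to an action $X^\varepsilon$ on $V$ which is linear outside $\varpi^{-1}(B)$.

Moreover, there is an action $X$ with linear part $V$ and a sequence $\varepsilon_j\to0$ of positive numbers such that $X$ is the rescaled copy of $X^{\varepsilon_j}$ near the orbit of $4^{-j}v$.
\end{lemma}
\begin{proof}
The fields are $H$-invariant, so they descend. In $[X^\varepsilon_\xi,X^\varepsilon_\eta]$ the term in $\varepsilon^2$ vanishes by hypothesis. Since $\vartheta$ is closed, the coefficient of $\varepsilon$ is
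\[ Y(\xi^R\beta_\eta-\eta^R\beta_\xi)=-Y(\beta_{[\xi,\eta]}). \]
Thus $X^\varepsilon=X^0+\varepsilon\dot X$ is an action. Let $\dot X_j$ be the pushforward of $\dot X$ by $x\mapsto4^{-j}x$. The supports of the $\dot X_j$ lie in the pairwise disjoint closed sets $4^{-j}\varpi^{-1}(B)$, which miss the origin. If $\varepsilon_j\to0$ fast enough, then $X=X^0+\sum_j\varepsilon_j\dot X_j$ converges in $C^\infty$. It is an action, and it agrees with $X^0$ to infinite order at the origin.
\end{proof}

\subsection{Characters and the modular class}

\begin{theorem}\label{thm:character}
Suppose that the stabilizer of some closed orbit in $V$ has a nonzero character. Then there is an action with linear part $V$ whose action algebroid is not linearizable.
\end{theorem}
\begin{proof}
Let $v$ be a minimal vector in the orbit and let $\chi$ be the character of $H$. Since $G$ is semisimple, $v\neq0$. A partition of unity on $G/H$ gives a function $\ell$ on $G$ with $\ell(gh)=\ell(g)+\chi(h)$. Take $\fe=\R$ and $\vartheta=d\ell$.

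The Euler field $\mathbf e$ of $V$ lifts to the field $y\mapsto v+y$ on $S$. Some homogeneous invariant polynomial of positive degree is nonzero at $v$. Subtracting its value at $v$ and multiplying by a constant multiple of $f$, we get an invariant function $f_1$ with $f_1=0$ and $\mathbf ef_1=1$ on $Gv$. Apply Lemma~\ref{lem:twist} with $Y(1)=f_1\mathbf e$. Along the orbit of $v_j=4^{-j}v$, the resulting action is the linear one, and
\[ \operatorname{div}X_\xi=\varepsilon_j\beta_\xi. \]

Since $\fg$ is unimodular, $\xi\mapsto\operatorname{div}X_\xi$ represents the modular class of the action algebroid, up to sign~\cite{ELW}. The modular class of $\fg\ltimes V$ is zero. If the algebroid were linearizable, there would be a function $k$ on a ball around the origin with $X_\xi k+\operatorname{div}X_\xi=0$ for all $\xi$.

For large $j$ this ball contains $\hat Kv_j$. The function $g\mapsto k(gv_j)+\varepsilon_j\ell(g)$ is then locally constant near $\hat KH$. This set is connected, because $\hat K$ is connected and meets every component of $H$. Evaluating on $H$ gives $\chi=0$, a contradiction.
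\end{proof}

\subsection{The criterion for actions}

\begin{theorem}\label{thm:actions}
Let $\fg$ be semisimple and let $V$ be a representation. Consider the following statements.
\begin{itemize}
\item[(a)] $V$ satisfies the Thurston condition.
\item[(b)] Every $\fg$-action on a vector bundle, with linear part $V$ on the base, is linearizable.
\item[(c)] Every $\fg$-action with linear part $V$ is linearizable.
\end{itemize}
Then (a) and (b) are equivalent, and they imply (c). All three are equivalent if there is no simple ideal of $\fg$ on which $\tr_V(\xi\eta)$ equals the Killing form.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:actions} shows that (a) implies (b), and (c) is the case of rank zero. Suppose that (a) fails at the minimal vector $v$. If $H$ has a nonzero character, then (c), and hence (b), fails by Theorem~\ref{thm:character}. Otherwise Lemma~\ref{lem:characters} shows that $H/H^0$ is finite and that $\fa=Z(\fh)\cap\fp$ is nonzero.

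Let $\fc\supset\fh$ be the centralizer of $\fa$ in $\fg$, and let $C$ be the corresponding connected subgroup. Both $\fa$ and $C$ are normalized by $H$. The Killing-orthogonal projection $\pr\colon\fc\to\fa$ is an $H$-equivariant Lie algebra homomorphism. It vanishes on the Lie algebra of $C\cap\hat K$, onto which $C$ retracts, so it integrates to a homomorphism $C\to\fa$. As in the previous proof, we obtain a closed, right $C$-invariant, $\fa$-valued form $\vartheta$ on $G$ which restricts to $\pr$ on $\fc$. Averaging over $H/H^0$ makes it $H$-equivariant. We use Lemma~\ref{lem:twist} with $\fe=\fa$ and this form.

\emph{Failure of (b).} Over the tube, the bundle $V\times\fg$ is $G\times_H(S\times\fg)$. The proof of Lemma~\ref{lem:twist} applies to the fiberwise linear fields $Y(\eta)=f\ad_\eta$ on $G\times S\times\fg$. It gives an action on $V\times\fg$ which covers the linear action on $V$. A nonzero $\xi\in\fa$ acts on the fiber over $4^{-j}v$ by $(1+\varepsilon_j)\ad_\xi$. In the linear model it acts by $\ad_\xi$ over each of its zeros. Since $\ad_\xi$ has a nonzero real eigenvalue, the action is not linearizable.

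It remains to show that (c) fails, unless the trace form equals the Killing form on a simple ideal. Let $\theta_i\colon\fg\to\fg_i$ be the projections onto the simple ideals. Each $\theta_i(\fa)$ is central in $\fc$ and lies in $\fp$.

\emph{Case 1: some $\xi\in\fa$ acts nontrivially on $N$.} Let $Y(\eta)$ be $f$ times the field $y\mapsto\eta y$ on $S$. Then $X^\varepsilon_\xi$ vanishes at $v$. Its derivative there is $\xi$ on $\fg/\fh$ and $(1+\varepsilon)\xi$ on $N$. For $\varepsilon>0$ the trace of the square of this derivative exceeds $\tr_V(\xi^2)$. In the linear action the derivative is $\xi$ at every zero. Hence $X$ is not linearizable.

\emph{Case 2: $\fa$ acts trivially on $N$, and $\theta_i(\fa)v\neq0$ for some $i$.} Let $Y(\eta)=f\cdot(\theta_i\eta)^L$, where $L$ denotes left-invariant extension. These fields annihilate the functions $\beta_\xi$, which are right $C$-invariant. Choose $\xi\in\fa$ with centralizer $\fc$ and with $(\theta_i\xi)v\neq0$. For small $\varepsilon>0$, solve
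\[ \eta+\varepsilon\,\theta_i(\pr\eta)=\xi,\qquad \eta\in Z(\fc). \]
At the points of $C\times S$ where $f=1$ we have $X^\varepsilon_\eta=\xi^L$. This is tangent to the $H$-orbits, since $\xi$ acts trivially on $N$. So $X^\varepsilon_\eta$ vanishes on a submanifold through $v$ of dimension
\[ \dim\fc-\dim\fh+\dim N=\dim V^\xi. \]
On the other hand, $\eta$ commutes with the semisimple operator $\xi$ and is close to it, so $V^\eta\subset V^\xi$. The inclusion is strict, because $\eta v=-\varepsilon\,\theta_i(\pr\eta)v\neq0$. The zero set of $\eta$ in the linear action is therefore of smaller dimension, and $X$ is not linearizable.

\emph{Case 3: $\fa$ acts trivially on $N$, and $\theta_i(\fa)\subset\fh$ for all $i$.} Then $\theta_i(\fa)\subset\fa$, so some $\fa\cap\fg_i$ contains an element $\xi\neq0$. It acts trivially on $\fh$ and on $N$, and $V\cong\fg/\fh\oplus N$. Thus $\tr_V(\xi^2)=\tr(\ad_\xi^2)\neq0$. On a simple ideal, the trace form of a real representation is a real multiple of the Killing form. The two forms are therefore equal on $\fg_i$.
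\end{proof}

\begin{remark}\label{rem:open}
Suppose that $\fg$ is absolutely simple and $V$ is absolutely irreducible. Then the trace form equals the Killing form only for the adjoint representation~\cite{AVE}. By Example~\ref{ex:adjoint} and Theorem~\ref{thm:character}, statements (a) and (c) are equivalent for all such $V$.

In general, we leave (c) undecided only when (T) fails, no stabilizer of a closed orbit has a nonzero character, and every failure of (T) falls under Case 3. For Lie algebroids two situations are left undecided. In the first, (T) fails but characters exist only on proper finite-index subgroups of the stabilizers. In the second, (T) holds but both (Z) and (P) fail.
\end{remark}

\appendix
\section{Lemmas about stabilizers}\label{app:stabilizers}

\begin{lemma}\label{lem:characters}
Let $H$ be a self-adjoint subgroup with no nonzero character. Then $H/H^0$ is finite. If moreover $Z(\fh)\cap\fp=0$, then $H^0$ has no nonzero character.
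\end{lemma}
\begin{proof}
The image of $\Delta$ in $H/H^0$ is a finitely generated central subgroup of some finite index $n$. The transfer $h\mapsto h^n$ is a homomorphism onto a finite-index subgroup of this image. If $H/H^0$ were infinite, we would obtain a nonzero character of $H$.

Suppose that $Z(\fh)\cap\fp=0$. Then $H^0/(\Delta\cap H^0)$ is generated by a compact torus and a connected semisimple group, so it has no nonzero character. A character $\chi$ of $H^0$ is therefore determined by its restriction to the central subgroup $\Delta\cap H^0$. Hence $\chi$ is invariant under conjugation by $H$. Its transfer is a character of $H$ which restricts to $[H:H^0]\chi$, so $\chi=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
We claim that an invariant neighborhood of the zero section of $G\times_HN$ embeds equivariantly as an open subset of $V$, and that the zero section goes to a closed orbit. This is clear for $(G,V)$. Suppose that it holds for $(H,N)$, and let $w\in N$ be minimal. The orbit of $[1,w]$ is closed in $G\times_HN$. After rescaling $w$, this orbit lies in a closed invariant subset of $V$ contained in the image of the embedding. It is therefore closed in $V$, and (G3) proves the claim for the next pair.

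Thus $H$ is the stabilizer of a closed orbit $\calO\subset V$. The isotropy algebra at $[g,x]$ is conjugate to $\fh_x$, which gives (3).

By (T), the group $H\cap\hat K$ has finitely many components. Its image in $\R^c$ is then a linear subspace. This subspace contains the image of $\Delta$, which is cocompact, so it is all of $\R^c$. The same applies to $H_w$ for each minimal $w$. Hence $H\cap\hat K=K\cdot(H_w\cap\hat K)$, and (2) follows from (G1).

It also follows that $H/K\cong(\fh\cap\fp)\times\R^c$ is contractible, so $\pi_1(K)=\pi_1(H)$. A linear form on $\fh$ which vanishes on $\fk+[\fh,\fh]$ therefore integrates to a character of $H^0$. By (T) it is zero, and this proves (1). Finally, $\dim\fk/[\fk,\fk]$ is the rank of $\pi_1(K)=\pi_2(\calO)$. Under (P) this equals $\dim\fh/[\fh,\fh]$, so (4) follows from (1).
\end{proof}

\section{A lemma about slices}

\begin{lemma}\label{lem:induction}
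Let $(H,N)$ be a slice pair, $K=K_H$, and $w\in N$ a minimal vector. Suppose that Theorem~\ref{thm:rigidity} holds for $(H',N')=(H_w,N\cap(\fh w)^\perp)$. Let $m(\lambda)$ be a smooth family of adapted structures near $Kw$, with $m(0)=m_0$. Then, near $Kw$ and for small $\lambda$, there is a smooth family of adapted isomorphisms with $F(0)=\Id$ and $F(\lambda)^*m(\lambda)=m_0$.
\end{lemma}
\begin{proof}
Write $A(\lambda)$ for the algebroids, and $K'=K_w=K_{H'}$. The constructions below apply equally to the action algebroids over $N\times Q$, where they commute with right translations by $Q$. We therefore omit $Q$ from the notation.

\emph{The slice.} A small ball $S$ around $w$ in $w+N'$ is a transversal for all small $\lambda$. The subbundle $A_S(\lambda)\subset S\times\fh$ equals $S\times\fh'$ at $\lambda=0$, and it always contains $S\times\fk'$. Orthogonal projection identifies it with $S\times\fh'$. This makes $A_S(\lambda)$ an adapted family for $(H',N')$ which is linear at $\lambda=0$. By hypothesis there are adapted isomorphisms $F_S(\lambda)\colon A_S(0)\to A_S(\lambda)$ near $w$.

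\emph{The $K$-saturation.} If $S$ is small, then $\Sigma=KS\cong K\times_{K'}S$ is an embedded transversal. Consider the map
\[ TK\times A\to A,\qquad (k\xi,a)\mapsto k(a-\xi),\qquad \xi\in\fk. \]
It relates $\xi^R$ to the section $-\xi$, and it relates $k\mapsto k^{-1}\alpha$ to $\alpha\in\Gamma(A)$. These sections generate $TK\times A$. Their brackets are related as well, because $\xi\in\fk$ acts on sections by $[\xi,\cdot\,]$. So the map is a Lie algebroid morphism.

It restricts to a fiberwise surjective morphism $TK\times A_S\to A_\Sigma$ over the submersion $K\times S\to\Sigma$. The fibers of this morphism are the orbits of $TK'=K'\ltimes\fk'$. Since $F_S$ is adapted, $\Id\times F_S$ descends to an isomorphism $F_\Sigma\colon A_\Sigma(0)\to A_\Sigma(\lambda)$. It is $K$-equivariant and fixes the sections in $\fk$.

\emph{A full neighborhood.} Regard the family as a single algebroid, and apply Theorem~\ref{thm:split} to the product of $\Sigma$ with the parameter space. By averaging we may take $\epsilon$ to be $K$-invariant. We obtain $K$-equivariant isomorphisms $A(\lambda)\cong p^!A_\Sigma(\lambda)$, smooth in $\lambda$, where $p$ is the projection of the normal bundle of $\Sigma$. A section $\xi\in\fk$ commutes with $\epsilon$. It therefore corresponds to the pair formed by its generating vector field on the normal bundle and its restriction to $\Sigma$.

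The normal bundle is isomorphic to $K\times_{K'}(S\times\fh w/\fk w)$. The base map of $F_\Sigma$ lifts to it equivariantly, by the identity on the last factor. This lift and $F_\Sigma$ define an isomorphism $p^!A_\Sigma(0)\to p^!A_\Sigma(\lambda)$ which is equivariant and fixes the sections in $\fk$. The induced isomorphism $F(\lambda)\colon A(0)\to A(\lambda)$ is adapted, and $F(0)=\Id$.
\end{proof}

\begin{thebibliography}{BLM19}

\bibitem[Ree52]{Reeb} G. Reeb, \emph{Sur certaines propri\'et\'es topologiques des vari\'et\'es feuillet\'ees}, Hermann, Paris, 1952.

\bibitem[Ste57]{Sternberg} S. Sternberg, Local contractions and a theorem of Poincar\'e, \emph{Amer. J. Math.} 79 (1957).

\bibitem[See64]{Seeley} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem[NR66]{NR} A. Nijenhuis and R. W. Richardson, Cohomology and deformations in graded Lie algebras, \emph{Bull. Amer. Math. Soc.} 72 (1966).

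\bibitem[AVE67]{AVE} E. M. Andreev, E. B. Vinberg and A. G. Elashvili, Orbits of greatest dimension in semi-simple linear Lie groups, \emph{Funct. Anal. Appl.} 1 (1967).

\bibitem[Kus67]{Kushnirenko} A. G. Kushnirenko, Linear-equivalent action of a semisimple Lie group in the neighborhood of a stationary point, \emph{Funct. Anal. Appl.} 1 (1967).

\bibitem[GS68]{GS} V. Guillemin and S. Sternberg, Remarks on a paper of Hermann, \emph{Trans. Amer. Math. Soc.} 130 (1968).

\bibitem[Her68]{Hermann} R. Hermann, The formal linearization of a semisimple Lie algebra of vector fields about a singular point, \emph{Trans. Amer. Math. Soc.} 130 (1968).

\bibitem[Bir71]{Birkes} D. Birkes, Orbits of linear algebraic groups, \emph{Ann. of Math.} 93 (1971).

\bibitem[Lun73]{Luna73} D. Luna, Slices \'etales, \emph{Bull. Soc. Math. France, M\'em.} 33 (1973).

\bibitem[Thu74]{Thurston} W. P. Thurston, A generalization of the Reeb stability theorem, \emph{Topology} 13 (1974).

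\bibitem[Lun75]{Luna75} D. Luna, Sur certaines op\'erations diff\'erentiables des groupes de Lie, \emph{Amer. J. Math.} 97 (1975).

\bibitem[SK77]{SK} M. Sato and T. Kimura, A classification of irreducible prehomogeneous vector spaces and their relative invariants, \emph{Nagoya Math. J.} 65 (1977).

\bibitem[Sto80]{Stowe} D. Stowe, The stationary set of a group action, \emph{Proc. Amer. Math. Soc.} 79 (1980).

\bibitem[Con85]{Conn} J. F. Conn, Normal forms for smooth Poisson structures, \emph{Ann. of Math.} 121 (1985).

\bibitem[RS90]{RS} R. W. Richardson and P. J. Slodowy, Minimum vectors for real reductive algebraic groups, \emph{J. London Math. Soc.} 42 (1990).

\bibitem[CG97]{CG} G. Cairns and \'E. Ghys, The local linearization problem for smooth $SL(n)$-actions, \emph{Enseign. Math.} 43 (1997).

\bibitem[ELW99]{ELW} S. Evens, J.-H. Lu and A. Weinstein, Transverse measures, the modular class and a cohomology pairing for Lie algebroids, \emph{Quart. J. Math.} 50 (1999).

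\bibitem[BW00]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Wei00]{Weinstein} A. Weinstein, Linearization problems for Lie algebroids and Lie groupoids, \emph{Lett. Math. Phys.} 52 (2000).

\bibitem[Zun03]{Zung} N. T. Zung, Levi decomposition of analytic Poisson structures and Lie algebroids, \emph{Topology} 42 (2003).

\bibitem[MZ04]{MonnierZung} P. Monnier and N. T. Zung, Levi decomposition for smooth Poisson structures, \emph{J. Differential Geom.} 68 (2004).

\bibitem[CM08]{CM} M. Crainic and I. Moerdijk, Deformations of Lie brackets: cohomological aspects, \emph{J. Eur. Math. Soc.} 10 (2008).

\bibitem[CF10]{CF} M. Crainic and R. L. Fernandes, Stability of symplectic leaves, \emph{Invent. Math.} 180 (2010).

\bibitem[BLM19]{BLM} H. Bursztyn, H. Lima and E. Meinrenken, Splitting theorems for Poisson and related structures, \emph{J. Reine Angew. Math.} 754 (2019).

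\bibitem[MZ22]{MarcutZeiser} I. M\u{a}rcu\c{t} and F. Zeiser, The Poisson linearization problem for $\mathfrak{sl}_2(\C)$, Parts I and II, arXiv:2212.07512 and arXiv:2212.07520.

\bibitem[JV26]{JV} P. Joshi and J. Villatoro, On the holonomy of Lie algebroids, arXiv:2608.19399.

\end{thebibliography}
\end{document}
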